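\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Ak}{\mathcal A}
\newcommand{\Bk}{\mathcal B}
\newcommand{\Mk}{\mathcal M}
\newcommand{\Nk}{\mathcal N}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\om}{\omega}
\newcommand{\gam}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cyl}{\operatorname{Cyl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cost}{\operatorname{cost}}

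\begin{document}

\title[Non-weakly mixing directions]{A dimension gap for non-weakly mixing directions and local spectral estimates on translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the size of the set of directions in which the flow on a translation surface fails to be weakly mixing. Theorem~\ref{th:gap} says that on a surface of genus $g$ this set is either the whole circle or has Hausdorff dimension at most $1-\delta_g$, where $\delta_g>0$ depends only on $g$. No genericity or Diophantine condition is imposed, so the result applies to the billiard in every rational polygon. It is deduced from Theorem~\ref{th:local}, which gives H\"older estimates for spectral measures along a sequence of scales, with an exponent that also depends only on $g$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the spectrum of straight-line flows on translation surfaces, which include the billiard flows in rational polygons. On every such surface the flow is uniquely ergodic in almost every direction \cite{KMS}, and Masur \cite{Mas92} showed that the exceptional directions have Hausdorff dimension at most $1/2$. The counterpart of the first statement for weak mixing is recent. Arana-Herrera, Chaika and Forni \cite{ACF} proved that almost every direction is weakly mixing unless the surface maps affinely onto a circle.

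Here we settle the counterpart of the second statement: do the directions that are not weakly mixing have dimension less than one? Avila and Delecroix \cite{AD} proved this for non-arithmetic Veech surfaces. To our knowledge, it has remained open for general surfaces and for general rational polygons.

There are two main results. Theorem~\ref{th:gap} answers the question affirmatively for every surface without a circle factor, with a bound depending only on the genus. Theorem~\ref{th:local} is quantitative. Outside a set of directions of dimension less than one, twisted ergodic integrals have a power saving along a sequence of times, uniformly over bounded sets of frequencies. It follows that the spectral measures vanish on sets of small packing dimension.

Our starting point is the scheme of approximation by lattice points that Bufetov, Marshall-Maldonado and Solomyak \cite[Section 3]{BMS} introduced for substitutions. They follow a line under a toral automorphism and record the nearest lattice points. While the nearest point evolves linearly, its components transverse to the line grow. A Liouville inequality keeps these components from being too small to begin with. So the nearest point must jump with logarithmic frequency, and the jumps produce cancellation in twisted sums.

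Two things prevent a direct application to our problem. A logarithmic frequency of jumps is too low to affect Hausdorff dimension, and a general surface obeys no Liouville inequality. We deal with the first by constructing Margulis functions that keep restoring a Liouville inequality along the Teichm\"uller geodesic (Section~\ref{sec:approx}). We deal with the second by perturbing the integer lattice at well-chosen scales (Section~\ref{sec:proof}). The perturbed lattice has a large Liouville exponent. What makes the argument close is that the time needed to force jumps does not depend on this exponent.

\section{Statement of results}

\subsection{Background}
A translation surface is a compact Riemann surface $X$ with a holomorphic $1$-form $\om\neq0$. We normalize the area to be one. Let $\phi^\theta_t$ be the unit speed flow in direction $\theta$. It preserves area, and it is defined until the orbit meets a zero of $\om$. For $f\in L^2(X)$, the spectral measure $\sigma^\theta_f$ is given by
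\[
\langle f\circ\phi^\theta_t,f\rangle=\int_\R e^{2\pi i\alpha t}\,d\sigma^\theta_f(\alpha).
\]
The direction $\theta$ is \emph{weakly mixing} if $\sigma_f^\theta$ has no atoms whenever $\int f=0$. We write $\|f\|_{\Lip}$ for the sum of $\sup|f|$ and the Lipschitz constant of $f$ in the flat metric.

Put $H=H^1(X,\R)$, $H_\Z=H^1(X,\Z)$, $\bx=[\re\om]$ and $\by=[\im\om]$. The plane $V=\R\bx+\R\by$ is the \emph{tautological plane}. The surface has a \emph{circle factor} if $V\cap H_\Z\ne\{0\}$. In that case integration of a form $\beta_1\re\om+\beta_2\im\om$ with integer periods gives an affine map onto $\R/\Z$, so no direction is weakly mixing. Every torus has a circle factor.

\subsection{The exceptional set and local spectral estimates}

\begin{theorem}\label{th:gap}
For every $g\ge2$ there is $\delta_g>0$ such that, on every translation surface of genus $g$ without a circle factor, the set of directions that are not weakly mixing has Hausdorff dimension at most $1-\delta_g$.
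\end{theorem}

A polygon is \emph{almost integrable} if it is drawn on the grid generated by reflecting a rectangle, or a triangle with angles $(\frac\pi2,\frac\pi4,\frac\pi4)$, $(\frac\pi3,\frac\pi3,\frac\pi3)$ or $(\frac\pi2,\frac\pi3,\frac\pi6)$. By \cite{ACF}, the unfolding of a rational polygon has no circle factor, except in two cases. Either the polygon is almost integrable, or its sides are parallel to two perpendicular axes and the lengths of all the sides parallel to one axis are commensurable. The genus of the unfolding is determined by the angles, so we obtain the following.

\begin{cor}
For a rational polygon outside these two classes, the billiard flow is weakly mixing in all directions but a set of Hausdorff dimension at most $1-\delta$, where $\delta>0$ depends only on the angles.
\end{cor}

Theorem~\ref{th:gap} follows from a quantitative statement.

\begin{theorem}\label{th:local}
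For every $g\ge2$ there are $\delta_g,\vartheta_g>0$ with the following property. Let $(X,\om)$ have genus $g$ and no circle factor. Then there are a sequence $T_k\to\infty$ and a set of directions $\mathcal E$ with $\dim_H\mathcal E\le1-\delta_g$ such that, for all $\theta\notin\mathcal E$ and $\alpha_0>0$, and all $k\ge k_0(\theta,\alpha_0)$,
\begin{equation}\label{eq:main}
\Bigl|\frac1T\int_0^Te^{-2\pi i\alpha t}f(\phi^\theta_tx)\,dt\Bigr|\le\|f\|_{\Lip}\,T_k^{-\vartheta_g}
\qquad(|\alpha|\le\alpha_0,\ T\ge T_k)
\end{equation}
for every Lipschitz function $f$ of mean zero and every $x$ whose orbit is defined on $[0,T]$.
\end{theorem}

\begin{cor}\label{cor:spec}
Under the same assumptions, with $r_k=1/(2T_k)$,
\[
\sigma^\theta_f\bigl([\alpha-r_k,\alpha+r_k]\bigr)\le\tfrac{\pi^2}4\|f\|_{\Lip}^2\,(2r_k)^{2\vartheta_g}.
\]
Moreover, if $\theta\notin\mathcal E$ and $f\in L^2(X)$ has mean zero, then $\sigma_f^\theta$ vanishes on every set of packing dimension less than $2\vartheta_g$.
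\end{cor}

\begin{remark}
(i) The exceptional set need not have dimension zero. For the regular pentagon its dimension is positive \cite{AD}.

(ii) On every surface, the directions with a bounded Teichm\"uller geodesic form a null set of dimension one \cite{KW}. Statements about almost every direction do not see this set. Theorem~\ref{th:gap} shows that, in the absence of a circle factor, its weakly mixing part has dimension one.

(iii) Our constants $\delta_g$ and $\vartheta_g$ are not effective. The sequence $T_k$ depends on how $V$ is approximated by integer classes, and it may be very sparse. We claim nothing beyond \eqref{eq:main} at intermediate times.
\end{remark}

\subsection{Comparison with earlier results}
Avila and Forni \cite{AF} proved weak mixing for almost every surface in a stratum of genus at least two. Avila and Leguil \cite{AL} showed that the exceptional surfaces have positive Hausdorff codimension. H\"older estimates for spectral measures of typical surfaces are due to Forni \cite{F22} and to Bufetov and Solomyak \cite{BS}; see \cite{AFS} for interval exchanges. These results do not cover a prescribed surface. In particular they do not cover polygons, whose unfoldings form a null set.

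For a prescribed surface the closest results are those of \cite{AD} and \cite{ACF}. Avila and Delecroix use the lattice property and the Galois conjugates of $V$. Their bound on the dimension is stated for each Veech surface separately, whereas ours is uniform, for instance over the infinitely many non-arithmetic Veech surfaces of genus two. The theorem of \cite{ACF} covers all surfaces. It builds on the expansion estimates of Chaika and Forni \cite{CF} and on partial rigidity, and it shows that the exceptional set is null. We do not use that theorem, so we also obtain a new proof of it.

Several of our tools are borrowed. Margulis functions built from rational subspaces originate in the work of Eskin, Margulis and Mozes \cite{EMMoz}. Summing over all possible histories of the nearest lattice point is in the spirit of the Erd\H os--Kahane argument, as used in \cite{BS}, and of the exclusion process of \cite{AF}. Section~\ref{sec:twisted} gives a version of the quantitative Veech criterion of \cite{BS,F22,AFS}, which refines \cite{Veech}.

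\subsection{Scheme of the proofs}
Fix a direction and a frequency $\alpha$. Follow the class $\alpha\by$ along the Teichm\"uller geodesic, measuring distances in the Hodge norm. Each time the geodesic visits a fixed open set while $\alpha\by$ is away from $H_\Z$, the twisted integrals shrink by a definite factor (Section~\ref{sec:twisted}). If this happens rarely, then the integer classes nearest to $\alpha\by$ form a sequence that seldom jumps and stays close to $V$.

Components transverse to $V$ expand on average (Section~\ref{sec:exp}). The difficulty is that a jump may land on a lattice point extremely close to $V$. In Section~\ref{sec:approx} we show that, if the lattice is well separated from $V$ at some initial moment, then sequences with few jumps exist only for an exponentially small set of directions. In Section~\ref{sec:proof} we arrange this separation on an arbitrary surface, at infinitely many scales. That is enough for a bound on Hausdorff dimension.

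\section{Expansion transverse to the tautological plane}\label{sec:exp}

\subsection{The Hodge norm}
The group $G=SL_2(\R)$ acts on translation surfaces. Let $r_\theta$ be the rotation by $\theta$, and put
\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad h_s=\begin{pmatrix}1&-s\\0&1\end{pmatrix}.
\]
Then $a_th_s=h_{e^{2t}s}a_t$. The vertical flow of $h_s\om$ is the flow on $\om$ with velocity $(s,1)$.

Let $\D=SO(2)\backslash G$ be the Teichm\"uller disc of $\om$, with base point $o$ and hyperbolic metric $\dist(\xi,\xi')=\log\|\xi'\xi^{-1}\|$. We denote an element of $G$ and its class in $\D$ by the same letter. The mean over a circle of radius $r$ is
\[
\Ak_rF(\xi)=\frac1{2\pi}\int_0^{2\pi}F(a_rr_\theta\xi)\,d\theta .
\]
The surface $z\om$ determines a Hodge star $J_z$ on $H$ and an inner product $(c,c')_z=\langle c,J_zc'\rangle$, where $\langle\cdot,\cdot\rangle$ is the intersection form. The symbol $\|\cdot\|_z$ denotes the resulting Euclidean norm on $H$ and on tensors; for linear maps it is the Hilbert--Schmidt norm. Let $V^\perp$ be the symplectic complement of $V$, and let $v:H\to V$ and $\pi:H\to V^\perp$ be the two projections.

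For a tangent vector $e$ at $z$, define a symmetric operator $S(e)$ by $\partial_e(c,c')=2(S(e)c,c')_z$. Then $\partial_eJ=2JS(e)$, and $S(e)$ anticommutes with $J$. We use three standard facts, for which see \cite[Section 2]{F02} and \cite[Section 2]{FMZ}.

\begin{itemize}
\item[(H1)] For every $z$, the spaces $V$ and $V^\perp$ are orthogonal, and the real and imaginary parts of $z\om$ form an orthonormal basis of $V$. In particular, area in $V$ does not depend on $z$, and
\begin{equation}\label{eq:taut}
\|\beta_1\bx+\beta_2\by\|^2_{a_th_s}=\beta_1^2e^{-2t}+(\beta_2+\beta_1s)^2e^{2t}.
\end{equation}
\item[(H2)] The map $z\mapsto J_z$ into the Siegel space is holomorphic. Thus $S(ie)=\pm JS(e)$.
\item[(H3)] If $|e|=1$, then $S(e)$ has eigenvalues $\pm1$ on $V$ and operator norm less than $1$ on $V^\perp$. In particular, $\|c\|_{z'}\le e^{\dist(z,z')}\|c\|_z$ for all $c\in H$.
\end{itemize}

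Let $\Cyl(\om)\subset H$ be the span of the Poincar\'e duals of the core curves of all flat cylinders on $\om$. It is a rational subspace, and it does not change along $G\om$.

\begin{lemma}\label{lem:cyl}
$V\subset\Cyl(\om)$.
\end{lemma}

\begin{proof}
Let $\theta$ be a uniquely ergodic direction without saddle connections; almost every direction qualifies \cite{KMS}. By \cite{Mas86} there are cylinders whose directions tend to $\theta$. Consider a weak limit of the normalized length measures on their core curves. A geodesic spends a proportion $O(r)$ of its time within distance $r$ of the zeros of $\om$, so the limit gives no mass to the zeros. It is invariant under $\phi^\theta$, so it is the area measure.

Now integrate closed forms vanishing near the zeros along the core curves. We find that their Poincar\'e duals, divided by their lengths, converge to $\pm[\im(e^{-i\theta}\om)]$. Two choices of $\theta$ give a basis of $V$.
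\end{proof}

The next proof uses the known fact that a class of constant Hodge norm vanishes on core curves; compare \cite{Aul}.

\begin{lemma}\label{lem:sub}
Let $c$ be a nonzero element of $H$ or of $\Hom(V,V^\perp)$. Then $z\mapsto\log\|c\|_z$ is subharmonic on $\D$. If $c\in\Cyl(\om)$ or $c\in\Hom(V,V^\perp)$, then $\Ak_r\log\|c\|>\log\|c\|$ at every point, for every $r>0$.
\end{lemma}

\begin{proof}
We regard $\Hom(V,V^\perp)$ as a subspace of $\operatorname{End}H$, extending maps by zero on $V^\perp$. A symmetric operator $S$ acts on $\operatorname{End}H$ by $c\mapsto Sc-cS$. In both cases, the norm of $c$ along a geodesic of the Siegel space has the form $\|e^{tS}c\|$. Its logarithm is convex in $t$, and the second derivative at $0$ vanishes only if $c$ is an eigenvector of $S$.

A holomorphic map between K\"ahler manifolds is harmonic. So the Laplacian of $\log\|c\|_z$ is the sum of these second derivatives for $S(e)$ and $S(ie)$, where $|e|=1$. This proves subharmonicity.

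Suppose that equality holds in the mean value inequality on some circle. The function is real analytic, so it is then harmonic on all of $\D$. Hence, at every point, $c$ is an eigenvector of every $S(e)$. The eigenvalue is linear in $e$, so $c$ is killed by $S(e)$ for some $e\ne0$. By (H3), this is impossible for $c\in\Hom(V,V^\perp)$.

If $c\in H$, then (H2) gives $S(e)c=0$ for all $e$, at every point. Therefore $c'=J_zc$ does not depend on $z$, and $\|c'\|_z=\|c\|_z$ is constant. For a cylinder with core curve $\gam$, the Cauchy--Schwarz inequality gives
\[
\|c'\|^2\ge c'(\gam)^2\cdot\frac{\text{height}}{\text{circumference}}.
\]
The last ratio is unbounded on $G\om$, so $c'(\gam)=0$. If $c\in\Cyl(\om)$, we conclude that $\|c\|^2=\langle c,c'\rangle=0$, a contradiction.
\end{proof}

\subsection{Orbit closures}
We work in a stratum of surfaces of area one. An affine invariant submanifold $\Mk$ is a closed $G$-invariant set which is linear in period coordinates. It is the support of a $G$-ergodic probability measure $\mu_\Mk$, and $\mu_\Mk$ is ergodic for $a_t$ by the Mautner phenomenon. The components of strata are examples. We need two results, both of which rest on \cite{EM}.

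\begin{theorem}[{\cite[Theorem 2.2 and Proposition 2.13]{EMM}}]\label{th:EMM}
Every closed $G$-invariant subset of a stratum is a finite union of affine invariant submanifolds. For every affine invariant submanifold $\Nk$, possibly empty, there is an $SO(2)$-invariant function $f_\Nk$ on the stratum, with values in $[1,\infty]$, such that:
\begin{enumerate}
\item[(a)] $f_\Nk$ is infinite exactly on $\Nk$, and its sublevel sets have compact closure in the complement of $\Nk$;
\item[(b)] there is $b$ such that $\Ak_rf_\Nk\le\frac12f_\Nk+b$ for all large $r$;
\item[(c)] the ratio $f_\Nk(\xi Y)/f_\Nk(Y)$ is bounded above and below, uniformly in $Y\notin\Nk$ and in $\xi$ near the identity.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{AAEKMU}}]\label{th:dev}
Let $\psi$ be a bounded continuous function on $\Mk$, and let $\eps>0$. There are $d<1$ and finitely many proper affine invariant submanifolds of $\Mk$ such that, for every $\om\in\Mk$ outside them, the set of $\theta$ with
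\[
\limsup_{T\to\infty}\Bigl|\frac1T\int_0^T\psi(a_tr_\theta\om)\,dt-\int\psi\,d\mu_\Mk\Bigr|\ge\eps
\]
has Hausdorff dimension at most $d$.
\end{theorem}

For $s\in[0,1]$ we can write
\begin{equation}\label{eq:horo}
h_s=b_s\,r_{\arctan s},\qquad b_s\ \text{lower triangular and bounded}.
\end{equation}
The conjugates $a_tb_sa_{-t}$ are bounded for $t\ge0$, and they converge to a diagonal matrix as $t\to\infty$. So, for compactly supported $\psi$, Theorem~\ref{th:dev} also holds with $h_s$, $s\in[0,1]$, in place of $r_\theta$.

From now on, fix an affine invariant submanifold $\Mk$ in genus $g\ge2$. Let $\Mk^\circ$ be the set of $Y\in\Mk$ at which $\dim\Cyl(Y)$ is maximal. Cylinders persist under small deformations. Hence $\Mk^\circ$ is open in $\Mk$, and $\Cyl(Y)$ is locally constant on it. The complement of $\Mk^\circ$ is closed and $G$-invariant, so it is a finite union of proper affine invariant submanifolds $\Nk_j$. Put
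\[
u=f_\emptyset+\sum_jf_{\Nk_j}.
\]

Let $\om\in\Mk^\circ$ have no circle factor, and regard $u$ as a function on $\D$. There are $\tau_0,b_0,C_0\ge1$, depending only on $\Mk$, such that $\Ak:=\Ak_{\tau_0}$ satisfies
\begin{equation}\label{eq:u}
\Ak u\le\tfrac12u+b_0,\qquad u(z')\le e^{C_0(1+\dist(z,z'))}u(z).
\end{equation}
We set
\[
W=\Cyl(\om),\qquad W_0=W\cap V^\perp,\qquad \Lambda=W\cap H_\Z .
\]
By Lemma~\ref{lem:cyl}, $W=V\oplus W_0$. Since there is no circle factor, $\pi$ is injective on $\Lambda$; in particular $W_0\ne0$.

\begin{lemma}\label{lem:drift}
There are $c_0,k\in(0,1]$ and $m_0\ge1$, depending only on $\Mk$, such that the following hold on $\D$.
\begin{enumerate}
\item[(i)] If $d(z)=\|c\|_z$, where $c$ is a nonzero element of $W_0$ or of $\Hom(V,W_0)$, then
\[
\Ak(\log d-k\log u)\ge\log d-k\log u+c_0 .
\]
\item[(ii)] Every nonzero element of $\Lambda^{\otimes j}$, $j\le4$, has norm at least $c_0u(z)^{-m_0}$ at $z$.
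\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $u(z)\ge4b_0$, then $\Ak\log u\le\log u-\log\frac43$ at $z$, by Jensen's inequality. Since $\log d$ is subharmonic, the gain is at least $k\log\frac43$.

If $u(z)<4b_0$, then $z\om$ lies in a fixed compact subset of $\Mk^\circ$. The quantity $\Ak\log d-\log d$ is continuous in the surface and in the unit tensor $c$, and it is positive by Lemma~\ref{lem:sub}. So it has a positive lower bound on this compact set. Since $\Ak\log u-\log u$ is bounded above, it suffices to take $k$ small.

(ii) For $n=\lceil\log_2u(z)\rceil$ we have $\Ak^nu(z)\le1+2b_0$. So $u(z')\le1+2b_0$ at some $z'$ within distance $n\tau_0$ of $z$. By compactness, nonzero integer tensors have norms bounded below at $z'$. By (H3), these norms change by a factor of at most $e^{4n\tau_0}$ between $z'$ and $z$.
\end{proof}

\section{Approximation of the tautological plane by lattice points}\label{sec:approx}

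In this section $\Bk\subset\D$ is a ball centred at $o$, and $\Gamma$ is a lattice in $W$, not necessarily equal to $\Lambda$. We assume that
\begin{equation}\label{eq:nondeg}
\|\zeta\|_z\ge\tfrac1{16}c_0\,u(z)^{-m_0}\qquad(z\in\Bk,\quad 0\ne\zeta\in\Gamma^{\otimes j},\quad j\le4).
\end{equation}
Let $D\ge1$ and $K\ge2$. A pair $(z_*,p_*)\in\Bk\times\Gamma$ is called \emph{$(D,K)$-separated} if $u(z_*)\le D$ and
\begin{equation}\label{eq:sep}
\|\pi q\|_{z_*}\ge D^{-1}\max\{1,\|v(q-x)\|_{z_*}\}^{-K}\qquad(0\ne q\in\Gamma,\quad x\in\{0,p_*\}).
\end{equation}
This condition plays the role of the Liouville inequality in \cite{BMS}.

In this section, unnumbered constants $c,C,b$ may depend on $\Mk$ and $K$. They do not depend on $\om$, $\Bk$, $\Gamma$ or $D$. The constants $c_0,c_1,m,C_1$ depend on $\Mk$ alone, and this distinction is essential in Section~\ref{sec:proof}.

\subsection{Margulis functions}
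A Borel function $\Theta:\Bk\to[1,\infty)$ is a \emph{Margulis function of rate $\eta$} if
\[
\Theta(z')\le C\,\Theta(z)\quad\text{for }\dist(z,z')\le\tau_0,\qquad\text{and}\qquad \Ak\Theta\le(1-\eta)\Theta+b .
\]
The second inequality is required at the points whose $\tau_0$-neighbourhood lies in $\Bk$. For example, if $0<\gam\le1$, then $u^\gam$ is a Margulis function of rate $\gam/2$, by \eqref{eq:u} and concavity.

We consider countable families $(d_i,R_i)$ of pairs of functions on $\D$. Each $d_i$ is a function $d$ as in Lemma~\ref{lem:drift}(i). Each $R_i$ is either a constant $\ge1$ or has the form $\max\{1,\|c\|_z\}$ with $c\in V$. One should think of $d_i$ as the distance from some object to $V$, and of $R_i$ as the size of the object.

\begin{lemma}\label{lem:layer}
Let $K'\ge1$ and $\kappa\in(0,1]$. Let $\gam>0$ be small enough in terms of $\Mk$ and $K'$, and let $\Theta\ge u^{2\gam}$ be a Margulis function of rate $\eta$. Suppose that
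\begin{equation}\label{eq:isol}
\#\bigl\{i:\ R_i(z)\le R,\ \ d_i(z)\le\kappa R^{-K'}\Theta(z)^{-1/(2\gam)}\bigr\}\le2
\end{equation}
for all $z\in\Bk$ and $R\ge1$. Put
\begin{gather*}
I(z)=\bigl\{i:\ d_i(z)\le\kappa(2R_i(z))^{-K'}\Theta(z)^{-1/(2\gam)}\bigr\},\\
\Phi_i=\bigl(u^kd_i^{-1}R_i^{-K'-1}\bigr)^\gam,\qquad
\Theta'(z)=\lambda\Theta(z)+\sum_{i\in I(z)}\Phi_i(z),
\end{gather*}
where $\lambda\ge1$ is a large constant. Then:
\begin{enumerate}
\item[(i)] if $\Theta'$ is finite at one point, it is a Margulis function of rate $\frac12\min\{\eta,c_0\gam\}$;
\item[(ii)] $d_i\ge c\,R_i^{-K'-1}(\Theta')^{-1/\gam}$ on $\Bk$, for all $i$;
\item[(iii)] if $d_i(z_*)\ge D^{-1}R_i(z_*)^{-K'}$ for all $i$, then
\[
\Theta'(z_*)\le C\bigl(\Theta(z_*)+(Du(z_*))^\gam\bigr).
\]
\end{enumerate}
Here $\lambda$ and the new constants depend only on $\Mk,K',\kappa,\gam,\eta$ and the constants of $\Theta$.
\end{lemma}

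\begin{proof}
By \eqref{eq:isol} with $R=2^j$, at most two indices $i\in I(z)$ have $R_i(z)\in[2^{j-1},2^j]$. Therefore
\begin{equation}\label{eq:sum}
\sum_{i\in I(z)}R_i(z)^{-\gam}\le C .
\end{equation}
This gives (iii). For (ii), use the definition of $I(z)$ if $i\notin I(z)$, and the inequality $\Phi_i\le\Theta'$ if $i\in I(z)$.

To prove (i), write $\Phi_i=e^{-\gam F_i}$. Over distances at most $\tau_0$, the function $F_i$ changes by at most a constant $\ell=\ell(\Mk,K')\ge1$. Since $\log R_i$ is subharmonic, Lemma~\ref{lem:drift} gives $\Ak F_i\ge F_i+c_0$. We have $e^{-x}\le1-x+x^2$ for $|x|\le1$. So for $\gam\le c_0/(2\ell^2)$,
\begin{equation}\label{eq:term}
\Ak\Phi_i\le(1-c_0\gam/2)\,\Phi_i .
\end{equation}

Now let $z,z'\in\Bk$ with $\dist(z,z')\le\tau_0$. If $i\notin I(z)$, then $d_i(z')\ge cR_i(z')^{-K'}\Theta(z)^{-1/(2\gam)}$. Since $u^\gam\le\Theta^{1/2}$, this implies $\Phi_i(z')\le C\Theta(z)R_i(z')^{-\gam}$. Using \eqref{eq:sum} at $z'$, we obtain
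\begin{equation}\label{eq:flux}
\sum_{i\in I(z')}\Phi_i(z')\le\sum_{i\in I(z)}\Phi_i(z')+C\,\Theta(z).
\end{equation}
It follows that $\Theta'(z')\le C\Theta'(z)$. Averaging \eqref{eq:flux} over $z'$ and using \eqref{eq:term} gives
\[
\Ak\Theta'\le\bigl(\lambda(1-\eta)+C\bigr)\Theta+(1-c_0\gam/2)\sum_{i\in I}\Phi_i+\lambda b .
\]
Here $C$ does not depend on $\lambda$, and we take $\lambda\ge2C/\eta$.
\end{proof}

Put $m=2m_0+2$.

\begin{prop}\label{prop:marg}
For every $K\ge2$ there is $\gam\in(0,1)$ with the following property. If $(z_*,p_*)$ is $(D,K)$-separated, then there are Margulis functions $\Theta_p$, $p\in\Gamma$, of rate $c_0\gam/2$ and with constants independent of $p$, such that:
\begin{enumerate}
\item[(i)] $\Theta_{p_*}(z_*)\le CD^{m^3\gam}$;
\item[(ii)] $\Theta_p(z)\ge c\,\|\pi p\|_z^{-\gam}$ for $p\ne0$;
\item[(iii)] $\Theta_{p'}(z)\le C(1+\|p-p'\|_z)\,\Theta_p(z)$.
\end{enumerate}
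\end{prop}

\begin{proof}
Let $K_1=K$, $K_2=2K_1+3$ and $K_3=K_2+1$. Let $\gam_j=m^{3-j}\gam$ for $0\le j\le3$, where $\gam$ is small in terms of $K_3$. Starting from $\Theta_0=u^{\gam_0}$, we apply Lemma~\ref{lem:layer} three times. Step $j$ uses the exponents $K_j$ and $\gam_j$, and it produces a function of rate $c_0\gam_j/2$.

Write $G_j=\Theta_j^{1/\gam_j}$, so that $G_j\ge u$. At step $j$ the threshold in \eqref{eq:isol} is
\[
\kappa R^{-K_j}G_{j-1}^{-m_0-1}.
\]
At each step $\kappa$ is a sufficiently small constant. By \eqref{eq:sep}, $\pi$ is injective on $\Gamma$, so none of the functions $d_i$ below vanishes.

\smallskip
{\bf Step 1: planes.} The indices are the planes $P$ that are spanned by vectors of $\Gamma$ and are graphs of linear maps $L_P:V\to W_0$. Let $n_P$ be the covolume of $v(P\cap\Gamma)$ in $V$. By (H1) it does not depend on $z$. Put $d_P=\|L_P\|_z$ and $R_P=\max\{1,n_P\}$.

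Let $e_1,e_2$ be an orthonormal basis of $V$ at $z$. Then
\[
\zeta_P=n_P\,(e_1+L_Pe_1)\wedge(e_2+L_Pe_2)
\]
is, up to sign, the wedge of a basis of $P\cap\Gamma$. We view it in $\Gamma^{\otimes2}$. Suppose that two distinct planes $P,P'$ have sizes at most $R$ and distances at most $\eps\le1$. Then $\zeta_P\otimes\zeta_{P'}-\zeta_{P'}\otimes\zeta_P$ is a nonzero element of $\Gamma^{\otimes4}$ of norm at most $CR^2\eps$. By \eqref{eq:nondeg}, $\eps\ge cR^{-2}u^{-m_0}$. This proves \eqref{eq:isol}.

Next we check the hypothesis of Lemma~\ref{lem:layer}(iii) at $z_*$. If $d_P\le1$, then $P\cap\Gamma$ has covolume at most $2n_P$, so it contains a vector $q\ne0$ with $\|q\|\le CR_P^{1/2}$. By \eqref{eq:sep},
\[
d_P\ge\|\pi q\|/\|v(q)\|\ge cD^{-1}R_P^{-(K+1)/2}\ge cD^{-1}R_P^{-K_1}.
\]
We obtain a Margulis function $\Theta_1$ with $\Theta_1(z_*)\le CD^{\gam_0}$ and
\begin{equation}\label{eq:planes}
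\|L_P\|\ge cR_P^{-K_1-1}G_1^{-1}\quad\text{on }\Bk .
\end{equation}

\smallskip
{\bf Step 2: vectors.} The indices are the primitive vectors $q\in\Gamma$. Put $d_q=\|\pi q\|_z$ and $R_q=\max\{1,\|v(q)\|_z\}$.

Suppose that two independent vectors $q,q'$ have sizes at most $R$ and distances at most $\eps\le1$. Let $\Delta\le R^2$ be the area spanned by $v(q)$ and $v(q')$. By \eqref{eq:nondeg},
\[
cu^{-m_0}\le\|q\wedge q'\|\le C(\Delta+R\eps).
\]
So either $\eps\ge cR^{-1}u^{-m_0}$, or $\Delta\ge cu^{-m_0}$. In the second case the plane $P$ spanned by $q$ and $q'$ is a graph. It has $n_P\le\Delta\le R^2$, and Cramer's rule gives $\|L_P\|\le CR\eps/\Delta$. In view of \eqref{eq:planes}, in both cases
\[
\eps\ge cR^{-2K_1-3}G_1^{-m_0-1}.
\]
Thus the set in \eqref{eq:isol} contains at most one pair $\pm q$.

The hypothesis of Lemma~\ref{lem:layer}(iii) follows from \eqref{eq:sep} with $x=0$. We obtain $\Theta_2$ with $\Theta_2(z_*)\le CD^{\gam_0}$ and
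\begin{equation}\label{eq:vectors}
\|\pi q\|\ge c\max\{1,\|v(q)\|\}^{-K_2-1}G_2^{-1}\quad\text{on }\Bk .
\end{equation}
This holds for primitive $q$, and hence for all nonzero $q\in\Gamma$.

\smallskip
{\bf Step 3: points seen from $p$.} Fix $p\in\Gamma$. The indices are all nonzero $q\in\Gamma$. Put $d_q=\|\pi q\|_z$ and $R^p_q=\max\{1,\|v(q-p)\|_z\}$. Applying \eqref{eq:vectors} to the difference of two indices proves \eqref{eq:isol}, with constants independent of $p$. Let $\Theta_p$ be the resulting function, and let $I^p$ and $\Phi_q^p$ be the associated objects.

Claim (i) follows from Lemma~\ref{lem:layer}(iii) and \eqref{eq:sep} with $x=p_*$. Claim (ii) is Lemma~\ref{lem:layer}(ii) for $q=p$.

For (iii), let $\varrho=1+\|p-p'\|_z$, so that $R^p_q\le\varrho R_q^{p'}$. We may assume that $\gam(K_3+1)\le1$. Then $\Phi_q^{p'}\le\varrho\,\Phi_q^p$ for all $q$. If $q\notin I^p$, then
\[
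d_q\ge c\,(\varrho R_q^{p'})^{-K_3}\Theta_2^{-1/(2\gam)},\qquad\text{so that}\qquad\Phi^{p'}_q\le C\varrho\,\Theta_2\,(R^{p'}_q)^{-\gam}.
\]
Summing over $q\in I^{p'}$ and using \eqref{eq:sum} gives (iii). Finally, (i) and (iii) show that every $\Theta_p$ is finite at $z_*$. So Lemma~\ref{lem:layer}(i) applies to all of them.
\end{proof}

We now pass from circles to pieces of horocycles. Put $c_1=c_0/(4\tau_0)$.

\begin{lemma}\label{lem:walk}
There are an integer $Q=e^{2\tau}\ge2$ and constants $b',r_0$, depending only on $\Mk$ and $K$, such that
\[
\frac1Q\sum_{j=0}^{Q-1}\Theta_p(a_\tau h_{j/Q}\,\xi)\le\tfrac18e^{-c_1\gam\tau}\,\Theta_p(\xi)+b'
\]
whenever the $r_0$-neighbourhood of $\xi$ lies in $\Bk$.
\end{lemma}

\begin{proof}
By rotation invariance, $\Ak^n$ is a mixture of the operators $\Ak_r$ with $0\le r\le n\tau_0$. Some interval of radii of length $\tau_0$ has weight at least $1/n$. Choose $\tau\le n\tau_0+1$ within distance $1$ of this interval, such that $Q=e^{2\tau}$ is an integer $\ge2$. Since $\Theta_p$ changes by a bounded factor over bounded distances,
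\[
\Ak_\tau\Theta_p\le Cn\,\Ak^n\Theta_p\le Cn\bigl(e^{-c_0\gam n/2}\,\Theta_p+C\bigr).
\]
For $s\in[j/Q,(j+1)/Q]$, the point $a_\tau h_{j/Q}\xi$ is within distance $1$ of $a_\tau h_s\xi$. By \eqref{eq:horo}, the latter is within bounded distance of $a_\tau r_{\arctan s}\xi$. So the mean in the statement is at most $C\Ak_\tau\Theta_p(\xi)$, with $C$ independent of $n$. Since $c_1\gam\tau\le c_0\gam n/4+c_1$, it suffices to take $n$ large.
\end{proof}

\subsection{Sequences of lattice points with few jumps}
For $s\in[0,1)$ put
\[
s_n=Q^{-n}\lfloor Q^ns\rfloor,\qquad z_n=z_n(s)=a_{n\tau}h_{s_n}.
\]
Then $z_0=o$ and $z_{n+1}=a_\tau h_{j/Q}z_n$, where $j$ is the $(n+1)$st digit of $s$ in base $Q$. Thus $(z_n)$ is a random walk with independent steps. Moreover,
\begin{equation}\label{eq:track}
\dist(z_n,z_{n'})\le|n-n'|\tau+1,\qquad\dist(z_n,a_th_s)\le|t-n\tau|+1 .
\end{equation}

Fix $\sigma,\delta_0>0$ and integers $0\le n_0<N$. A \emph{path} for $s$ is a sequence $p_0,\dots,p_N\in\Gamma$ in which $p_n\ne p_{n-1}$ is allowed only if all nonzero elements of $\Gamma$ have norm at least $\sigma$ at $z_n$. The differences $p_n-p_{n-1}$ correspond to the digits of \cite[Section 3]{BMS}. We define
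\begin{multline*}
\cost(p)=\log(2+\|p_0\|_o)+\sum_{n:\,p_n\ne p_{n-1}}\log\bigl(2+\|p_n-p_{n-1}\|_{z_n}\bigr)\\
+\#\bigl\{n_0\le n<N:\ p_n=0\ \text{ or }\ \|\pi p_n\|_{z_n}>\delta_0\bigr\}.
\end{multline*}
Put $C_1=(m^3+1)/c_1$. This constant does not depend on $K$.

\begin{prop}\label{prop:paths}
Let $K\ge2$, with $\gam,\tau,r_0$ as above. There is $\delta_0>0$ such that for every $\sigma>0$ there is $c_2>0$ with the following property. Suppose that $\Bk$ has radius at least $N\tau+r_0+1$, and that
\[
n_0\tau\le\log D,\qquad C_1\log D\le(N-n_0)\tau\le2C_1\log D .
\]
Let $\Omega$ be the set of $s\in[0,1)$ that admit a path of cost at most $c_2N$ for which $(z_{n_0},p_{n_0})$ is $(D,K)$-separated. Then $\Omega$ is a union of $Q$-adic intervals of length $Q^{-N}$, and
\[
|\Omega|\le C_\om D^{-\gam/2}.
\]
The constants $\delta_0,c_2$ depend only on $\Mk,K,\sigma$. The constant $C_\om$ may also depend on $u(o)$.
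\end{prop}

\begin{proof}
Membership in $\Omega$ depends only on the first $N$ digits of $s$. To bound the measure, we give each path the weight $e^{-E\cost(p)}$, where $E$ is a large constant. If all nonzero elements of $\Gamma$ have norm at least $\sigma$ at $z$, a packing argument gives
\begin{equation}\label{eq:jumps}
\sum_{0\ne q\in\Gamma}(2+\|q\|_z)^{1-E}\le\eps_E,
\end{equation}
where $\eps_E$ depends only on $g,\sigma,E$ and tends to $0$ as $E\to\infty$.

Fix the first $n_0$ digits of $s$, and fix $p_*$ such that $(z_{n_0},p_*)$ is $(D,K)$-separated. Let $\Theta_p$ be given by Proposition~\ref{prop:marg}. For $n_0\le n\le N$ put
\[
Z_n=\sum e^{-E\cost_n}\,\Theta_{p_n}(z_n).
\]
The sum is over all pieces of paths $p_{n_0}=p_*,p_{n_0+1},\dots,p_n$. The quantity $\cost_n$ collects the jump terms with index in $(n_0,n]$ and the counting terms with index in $[n_0,n)$. So $Z_n$ depends on the first $n$ digits of $s$.

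Write $\beta=e^{-c_1\gam\tau}$. By Proposition~\ref{prop:marg}(ii), we can choose $\delta_0$ so that $p\ne0$ and $\|\pi p\|\le\delta_0$ imply $\Theta_p\ge8b'/\beta$. Consider a piece ending at $p_n=p$. By Proposition~\ref{prop:marg}(iii) and \eqref{eq:jumps}, for large $E$ the sum of $\Theta_{p_{n+1}}(z_{n+1})$ over all continuations, with their jump weights, is at most $2\Theta_p(z_{n+1})$.

Now average over the next digit, using Lemma~\ref{lem:walk}. If $p\ne0$ and $\|\pi p\|_{z_n}\le\delta_0$, the mean of $\Theta_p(z_{n+1})$ is at most $\frac14\beta\,\Theta_p(z_n)$. Otherwise the mean is at most $(1+b')\Theta_p(z_n)$, and the weight gains a factor $e^{-E}$. For large $E$ we have $e^{-E}(1+b')\le\frac14\beta$. Thus in both cases the conditional mean of $Z_{n+1}$ is at most $\beta Z_n$. By Proposition~\ref{prop:marg}(i), the mean of $Z_N$ is therefore at most
\[
CD^{m^3\gam}e^{-c_1\gam\tau(N-n_0)}\le CD^{-\gam}.
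\]

By \eqref{eq:nondeg} at $o$ and by \eqref{eq:jumps}, the total weight of all initial pieces $p_0,\dots,p_{n_0}$ is at most $C_\om(1+\eps_E)^{n_0}$. This is at most $C_\om D^{\gam/4}$ once $\eps_E\le\gam\tau/4$. Since $\Theta_p\ge1$, the total weight of the paths with $(z_{n_0},p_{n_0})$ separated has mean at most $C_\om D^{-3\gam/4}$.

For $s\in\Omega$ this total weight is at least $e^{-Ec_2N}$. With $c_2=\gam\tau/(4E(1+2C_1))$ we have $e^{-Ec_2N}\ge D^{-\gam/4}$, and Markov's inequality completes the proof.
\end{proof}

\section{Cancellation in twisted ergodic integrals}\label{sec:twisted}

Fix a surface $Y_*\in\Mk^\circ$ without vertical saddle connections; a suitable rotation of any point of $\Mk^\circ$ will do. Vertical segments are oriented upwards and contain no zeros. We write $\|\cdot\|_{\R/\Z}$ for the distance to the nearest integer.

\begin{lemma}\label{lem:box}
There are an open neighbourhood $U$ of $Y_*$ and constants $0<\ell_0<\ell_1$ and $C_U,\sigma_U>0$ with the following property. Every $Y\in U$ contains an embedded rectangle $\Pi$ without zeros, of height $\ell_0$ and width at most $1$, and has integer homology classes $\gam_1,\dots,\gam_l$, such that:
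\begin{enumerate}
\item[(i)] the Hodge distance from any real cohomology class $c$ to the integer lattice is at most $C_U\max_j\|c(\gam_j)\|_{\R/\Z}$;
\item[(ii)] for every $j$, each vertical segment of length at least $\ell_1$ contains two full crossings $I,I'$ of $\Pi$ whose initial points are a time $\int_{\gam_j}\im Y$ apart, and the three remaining pieces of the segment have length at least $\ell_0$;
\item[(iii)] nonzero integer classes have norm at least $\sigma_U$, and if $Y\in\Mk$, then every integer class within distance $\sigma_U$ of $\Cyl(Y)$ lies in $\Cyl(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the absence of vertical saddle connections, every infinite vertical half-orbit is dense. This applies to $Y_*$ and to its connected finite unbranched covers.

Fix a short horizontal segment $I_0$ without zeros. Each vertical segment with both ends in the interior of $I_0$ closes up along $I_0$ to a loop. We claim that these loops generate the integer homology. Otherwise they would all lift to loops in some nontrivial connected cyclic cover. In that cover, an orbit starting in one lift of $I_0$ would never meet the interior of another lift, which contradicts density.

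Choose finitely many such segments whose classes $\gam_j$ generate. Each element of a fixed integer basis is an integer combination of the $\gam_j$, and this gives (i) near $Y_*$; compare the lattice lemma in \cite[Section 4]{BMS}.

Take $\ell_0$ so small that the rectangle $\Pi$ of height $\ell_0$ over $I_0$ is embedded and free of zeros, and that the chosen segments are longer than $2\ell_0$. Prolong the $j$th segment slightly more than $\ell_0$ downwards and $2\ell_0$ upwards, decreasing $\ell_0$ if necessary, and thicken it to a thin immersed rectangle. All these rectangles persist on nearby surfaces.

To prove (ii), it remains to see that on all surfaces close enough to $Y_*$, every long enough vertical segment meets the base of each thin rectangle. If not, passing to a limit gives a complete vertical path on $Y_*$, possibly through a zero, that misses an open horizontal segment. Such a path contains an infinite half-orbit, and this contradicts density again.

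Finally, (iii) holds because $\Cyl(Y)$ is a locally constant rational subspace on $\Mk^\circ$.
\end{proof}

Fix $s\in[0,1)$ and $\tau>0$. Let $\phi_t$ be the vertical flow of $h_s\om$, and put $Y_t=a_th_s\om$. For a Lipschitz function $f$, set
\[
M_\alpha(\ell)=\sup_{T\ge\ell,\ x}\ \Bigl|\frac1T\int_0^Te^{-2\pi i\alpha t}f(\phi_tx)\,dt\Bigr| .
\]
This is a non-increasing function of $\ell$.

An integer $n\ge0$ is a \emph{visit} if $Y_t\in U$ for some $t\in[n\tau,(n+1)\tau)$. We fix one such time and call it $t(n)$. Given $\alpha\in\R$ and $\delta>0$, the visit is \emph{quiet} if $\alpha\by$ is within distance $\delta$ of $H_\Z$ in the Hodge norm of $Y_{t(n)}$. Otherwise it is \emph{noisy}.

\begin{lemma}\label{lem:veech}
For all $\kappa,\delta>0$ there are $c,C>0$, depending only on $\kappa,\delta,\tau,U$, such that the following holds. If $[0,N]$ contains at least $\kappa N$ noisy visits, then
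\[
M_\alpha\bigl(\ell_1e^{(N+1)\tau}\bigr)\le Ce^{-cN}\|f\|_{\Lip}.
\]
If $\int f=0$ and $[0,N]$ contains at least $\kappa N$ visits, then the same bound holds for $M_0$.
\end{lemma}

\begin{proof}
Let $t=t(n)$ for a visit $n$. An orbit segment of duration at least $\ell_1e^t$ splits into pieces of duration between $\ell_1e^t$ and $2\ell_1e^t$. On $Y_t$ these pieces have length between $\ell_1$ and $2\ell_1$, so Lemma~\ref{lem:box}(ii) applies to each of them. Points at the same height in $\Pi$ are at distance at most $e^{-t}$ on $\om$. Since $[\im Y_t]=e^{-t}\by$, the crossings $I$ and $I'$ are a time $\by(\gam_j)$ apart for the flow $\phi$.

If the visit is noisy, choose $j$ with $\|\alpha\by(\gam_j)\|_{\R/\Z}>\delta/C_U$. The twisted integral over $I'$ equals $e^{-2\pi i\alpha\by(\gam_j)}$ times the one over $I$, up to an error of at most $\ell_0\|f\|_{\Lip}$. We bound the twisted averages over $I$ and over the three remaining pieces by $M_\alpha(\ell_0e^t)$. This gives
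\begin{equation}\label{eq:rec}
M_\alpha(\ell_1e^t)\le(1-c\delta^2)\,M_\alpha(\ell_0e^t)+e^{-t}\|f\|_{\Lip}.
\end{equation}
Among the noisy visits with $n\ge\kappa N/2$, select at least $cN-1$ whose times differ by at least $\log(\ell_1/\ell_0)$. Iterating \eqref{eq:rec} along them proves the first claim.

For the second claim we may assume that $f$ is real. Let $M^+(\ell)$ and $M^-(\ell)$ be the supremum and the infimum of the untwisted averages over durations at least $\ell$. Integrating in $x$ shows that $M^-\le0\le M^+$. At any visit, let $A$ be the average of $f$ over one fixed crossing of $\Pi$. Every piece contains a crossing that occupies a proportion at least $\ell_0/(2\ell_1)$ of it and has average within $e^{-t}\|f\|_{\Lip}$ of $A$. Hence
\[
M^+(\ell_1e^t)\le M^+(\ell_0e^t)-\frac{\ell_0}{2\ell_1}\bigl(M^+(\ell_0e^t)-A\bigr)+e^{-t}\|f\|_{\Lip},
\]
and a symmetric lower bound holds for $M^-$. Subtracting, we see that $M^+-M^-$ satisfies an inequality of the form \eqref{eq:rec}, with factor $1-\ell_0/(2\ell_1)$ and twice the error term. We iterate as before.
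\end{proof}

\section{Proof of Theorems \ref{th:gap} and \ref{th:local}}\label{sec:proof}

We prove the following for every $\Mk$. There are positive constants $\delta_\Mk,\vartheta_\Mk$ and finitely many proper affine invariant submanifolds of $\Mk$ such that the conclusion of Theorem~\ref{th:local} holds, with these constants, for every $\om\in\Mk$ that lies outside the submanifolds and has no circle factor. Theorem~\ref{th:local} then follows by induction on $\dim\Mk$, because the strata of genus $g$ have finitely many components in total.

The first submanifolds that we remove are the $\Nk_j$, so that $\om\in\Mk^\circ$.

\subsection{Choice of scales}
The next lemma uses a classical argument from Diophantine approximation. Apart from the injectivity of $\pi$ on $\Lambda$, it needs no information about the surface. Norms in its statement and proof are taken at $o$.

\begin{lemma}\label{lem:scales}
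There are numbers $\rho_k\ge2^k$ and vectors $q_k\in\Lambda$, with $q_k=0$ or $\|q_k\|\ge4^k$, such that every $q\in\Lambda$ with $\|q\|\le\rho_k$ and $\|\pi q\|\le\rho_k^{-3}$ lies in $\Z q_k$.
\end{lemma}

\begin{proof}
Let $F(\rho)$ be the set of $q\in\Lambda$ with $\|q\|\le\rho$ and $\|\pi q\|\le\rho^{-3}$. Let $\rho\le\rho'\le2\rho$. Since $\dim V=2$, the wedge of three vectors of $F(\rho)\cup F(\rho')$ has norm $O(\rho^{-1})$. So for large $\rho$ this union spans a space of dimension at most two.

Suppose that $F(\rho)$ spans a plane for all large $\rho$. By the previous paragraph, the plane does not depend on $\rho$. Fix a nonzero $q\in\Lambda$ in it. By Cramer's rule, $q$ is a combination of two vectors of $F(\rho)$ with coefficients $O(\rho)$. Then $\|\pi q\|=O(\rho^{-2})$ for all large $\rho$, so $\pi q=0$. This is a contradiction.

Hence there are arbitrarily large $\rho$ for which $F(\rho)\subset\Z q$ with $q\in F(\rho)$. The nonzero vectors $q$ that arise tend to infinity, because $\pi$ is injective on $\Lambda$. It remains to pass to a subsequence.
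\end{proof}

The eight surfaces $r_{j\pi/4}\om$ have the same $V$, $\Lambda$ and Hodge norm, so the same $\rho_k$ serve for all of them. It therefore suffices to treat the flows with velocity $(s,1)$, $s\in[0,1)$. Passing to unit speed changes times and frequencies by bounded factors.

\subsection{Choice of constants}
The order of the choices matters. Each of the following constants depends only on $\Mk$. First put
\[
C_2=\max\{4,C_0\},\quad C_3=\tfrac14+C_1C_2,\quad C_4=3C_3+5,\quad K=5C_4+8g+2 .
\]
There is no circularity here, because $C_1$ does not depend on $K$. This $K$ determines $\gam$, $\tau$, $Q$ and $\delta_0$. Put $\sigma=\frac12e^{-\tau-1}\sigma_U$, take $c_2$ from Proposition~\ref{prop:paths}, and let
\[
\eps=\min\Bigl\{\frac1{100\,C_3},\ \frac{c_2}{6(\tau+4)}\Bigr\}.
\]

By ergodicity, there is an integer $L\ge2$ for which the closed set
\[
\{Y\in\Mk:\ a_tY\notin U\ \text{ for }0\le t\le(L-1)\tau\}
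\]
has measure less than $\eps/4$. Choose a compactly supported continuous function $\psi:\Mk\to[0,1]$ that vanishes on this set and has integral greater than $1-\eps/2$. Apply Theorem~\ref{th:dev} to $\psi$ with deviation $\eps/4$, and remove the submanifolds that it produces.

If $[n,n+L)$ contains no visit, then $\psi(Y_t)=0$ for all $t\in[n\tau,(n+1)\tau)$. So there is a set $\mathcal E_1\subset[0,1)$ of dimension at most $d=d(\Mk)<1$ such that, for $s\notin\mathcal E_1$ and all large $N$,
\begin{equation}\label{eq:visits}
\#\{0\le n\le N:\ [n,n+L)\text{ contains no visit}\}\le\eps N .
\end{equation}
Finally, choose $\delta\in(0,\sigma_U)$ so small that $\delta'=2e^{\tau+1}\delta$ satisfies
\begin{equation}\label{eq:delta}
e^{2L\tau+1}\delta'<\min\{1,\ \delta_0,\ \sigma/2\}.
\end{equation}

\subsection{Perturbation of the lattice}
Let $\rho=\rho_k$ be large. Put
\[
D=\rho^{C_2},\qquad n_0=\Bigl\lceil\frac{\log\rho}{4\tau}\Bigr\rceil,\qquad N=n_0+\Bigl\lceil\frac{C_1\log D}{\tau}\Bigr\rceil .
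\]
Then $e^{n_0\tau}\asymp\rho^{1/4}$ and $e^{N\tau}\asymp\rho^{C_3}$. Let $\Bk$ be the ball of radius $(C_3+1)\log\rho$ about $o$.

There are $c_\om>0$, independent of $\rho$, and $B\in\Hom(W,W_0)$ such that $\|B\|_o\le\rho^{-C_4}$ and
\begin{equation}\label{eq:B}
\|\pi q+Bq\|_o\ge c_\om\,\rho^{-C_4}\|q\|_o^{-2g}\qquad(0\ne q\in\Lambda).
\end{equation}
Indeed, choose $B$ uniformly at random from the ball of radius $\rho^{-C_4}$. For a given $q$, inequality \eqref{eq:B} fails with probability $O(c_\om\|q\|_o^{-2g-1})$. The sum over $q$ is less than $1$ if $c_\om$ is small.

Put $\Gamma=(\mathrm{Id}+B)\Lambda$. By (H3),
\begin{equation}\label{eq:Bsmall}
\|B\|_z\le\rho^{2C_3+2-C_4}=\rho^{-C_3-3}\qquad(z\in\Bk).
\end{equation}
So $\mathrm{Id}+B$ changes norms by a factor of at most $2$ at every point of $\Bk$, and \eqref{eq:nondeg} follows from Lemma~\ref{lem:drift}(ii).

Proposition~\ref{prop:paths} now gives a set $\Omega_k$ of measure $O(D^{-\gam/2})=O(\rho_k^{-2\gam})$. It is a union of intervals of length $Q^{-N}\asymp\rho_k^{-2C_3}$. Since $\rho_k\ge2^k$, the set $\mathcal E_2=\limsup_k\Omega_k$ satisfies
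\[
\dim_H\mathcal E_2\le1-\gam/C_3 .
\]

Write $v(q_k)=\beta_{1,k}\bx+\beta_{2,k}\by$. Let $\mathcal E_3$ be the set of $s\in[0,1)$ such that $q_k\ne0$ and $|\beta_{2,k}+\beta_{1,k}s|\le\|q_k\|_o^{1/2}$ for infinitely many $k$. For large $k$ we have $\|v(q_k)\|_o\ge\frac12\|q_k\|_o$. So the $k$th condition confines $s$ to an interval of length $O(\|q_k\|_o^{-1/2})=O(2^{-k})$. Thus $\dim_H\mathcal E_3=0$.

The dimension of $\mathcal E_1\cup\mathcal E_2\cup\mathcal E_3$ is therefore at most $\max\{d,1-\gam/C_3\}$, which is less than $1$ and depends only on $\Mk$.

\subsection{Noisy visits have positive frequency}

\begin{lemma}\label{lem:noisy}
Let $s\notin\mathcal E_1\cup\mathcal E_2\cup\mathcal E_3$ and $\alpha_0>0$. For all large $k$ and all $\alpha$ with $\rho_k^{-1/8}\le|\alpha|\le\alpha_0$, the interval $[0,N]$ contains more than $\eps N/L$ noisy visits.
\end{lemma}

\begin{proof}
Suppose that for some large $k$ and some such $\alpha$ there are at most $\eps N/L$ noisy visits in $[0,N]$. We show that $s\in\Omega_k$, which is a contradiction. How large $k$ must be depends on $\om$, $s$ and $\alpha_0$, but not on $\alpha$.

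\smallskip
{\bf Step 1: the path.} Let $n_1<\dots<n_l$ be the quiet visits in $[0,N]$, and put $n_{l+1}=N+1$. Call the gap $\Delta_i=n_{i+1}-n_i$ \emph{long} if $\Delta_i>2L$, and \emph{short} otherwise.

By \eqref{eq:visits} and our assumption, at most $2\eps N$ of the windows $[n,n+L)\subset[0,N+1)$ contain no quiet visit. A long gap contains at least $\Delta_i/2$ such windows, and $[0,n_1)$ contains at least $n_1-L$. Therefore
\begin{equation}\label{eq:gaps}
n_1+\sum_{\Delta_i\text{ long}}\Delta_i\le4\eps N+L\le5\eps N .
\end{equation}
In particular $l\ge1$. By the choice of $\eps$, we have $5\eps N\le n_0/4$ and $e^{5\eps N\tau+1}\le\rho^{1/10}$.

At a quiet visit $n_i$ there is an integer class within distance $\delta$ of $\alpha\by\in W$. By Lemma~\ref{lem:box}(iii) it lies in $\Lambda$. Its norm at $z_{n_i}$ is $O(\rho^{C_3})$, by \eqref{eq:taut}. Let $p^{(i)}\in\Gamma$ be its image under $\mathrm{Id}+B$. By \eqref{eq:track} and \eqref{eq:Bsmall}, $\|\alpha\by-p^{(i)}\|_{z_{n_i}}\le\delta'$. Hence
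\begin{equation}\label{eq:near}
\|\alpha\by-p^{(i)}\|_{z_n}\le\delta'e^{|n-n_i|\tau+1}\qquad(0\le n\le N).
\end{equation}
Define $p_n=p^{(1)}$ for $n<n_1$, and $p_n=p^{(i)}$ for $n_i\le n<n_{i+1}$. At every visit $n\le N$, the nonzero elements of $\Gamma$ have norm at least $\sigma$ at $z_n$. So $(p_n)$ is a path.

\smallskip
{\bf Step 2: its cost.} Let $n\ge n_0$, and let $n_i$ be the last quiet visit up to $n$. By \eqref{eq:gaps}, $n_i\ge\frac34n_0$. So $\|\alpha\by\|_{z_{n_i}}\ge\rho^{-1/8+3/16}>\delta'$, and $p_n\ne0$.

Consider a short gap. Since $\pi\by=0$, \eqref{eq:near} and \eqref{eq:delta} give $\|\pi p_n\|_{z_n}\le\delta_0$ throughout the gap. If $i<l$, they also give $\|p^{(i+1)}-p^{(i)}\|_{z_{n_{i+1}}}<\sigma$, so $p^{(i+1)}=p^{(i)}$. Thus short gaps cost nothing.

By \eqref{eq:near}, a long gap costs at most $\Delta_i+\log(2+2e^{\Delta_i\tau+1})\le(\tau+4)\Delta_i$. The initial term is at most $n_1\tau+O(1)$. By \eqref{eq:gaps},
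\[
\cost(p)\le6(\tau+4)\eps N\le c_2N .
\]

\smallskip
{\bf Step 3: separation at time $n_0$.} Write $z_*=z_{n_0}$ and $\|\cdot\|_*$ for the norm at $z_*$. By \eqref{eq:u}, $u(z_*)=O(\rho^{C_0/4})$, so $u(z_*)\le D$.

Let $x\in\{0,p_{n_0}\}$. Put $\alpha'=0$ if $x=0$, and $\alpha'=\alpha$ otherwise. By \eqref{eq:near} and \eqref{eq:gaps},
\begin{equation}\label{eq:x}
\|v(x)-\alpha'\by\|_*\le\rho^{1/10},\qquad\|v(x)\|_*\le\rho^{1/3}.
\end{equation}
Let $0\ne q\in\Lambda$ and $\tilde q=q+Bq$, so that $v(\tilde q)=v(q)$. Put $R=\max\{1,\|v(\tilde q-x)\|_*\}$. We must show that $\|\pi\tilde q\|_*\ge D^{-1}R^{-K}$. We may assume that $\|\pi\tilde q\|_*\le1$, and then
\begin{equation}\label{eq:size}
\|q\|_o\le2\|\tilde q\|_o\le C\rho^{1/4}\|\tilde q\|_*\le C\rho^{1/4}(\rho^{1/3}+R).
\end{equation}

\emph{Case 1: $R\le\rho^{1/5}$.} Then $\|q\|_o\le\rho$ by \eqref{eq:size}. We claim that $q\notin\Z q_k$. Indeed, suppose that $q=jq_k$ with $j\ne0$. Since $s\notin\mathcal E_3$, we have $|j(\beta_{2,k}+\beta_{1,k}s)-\alpha'|\ge1$. By \eqref{eq:taut} and \eqref{eq:track}, $\|v(q)-\alpha'\by\|_*\ge e^{-1}\rho^{1/4}$. Together with \eqref{eq:x}, this contradicts $R\le\rho^{1/5}$.

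Lemma~\ref{lem:scales} now gives $\|\pi q\|_o>\rho^{-3}$, whereas $\|Bq\|_o\le\rho^{1-C_4}\le\frac12\rho^{-3}$. Hence
\[
\|\pi\tilde q\|_*\ge c\rho^{-1/4}\rho^{-3}\ge\rho^{-4}\ge D^{-1}.
\]

\emph{Case 2: $R>\rho^{1/5}$.} Then $\|q\|_o\le R^4$ by \eqref{eq:size}. By \eqref{eq:B},
\[
\|\pi\tilde q\|_*\ge c\,c_\om\,\rho^{-1/4-C_4}R^{-8g}\ge R^{-5C_4-8g-2}=R^{-K}.
\]

Thus $(z_{n_0},p_{n_0})$ is $(D,K)$-separated. With Step 2, this shows that $s\in\Omega_k$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Put $T_k=\rho_k^{C_3+1}$. For large $k$ we have $T_k/2\ge\ell_1e^{(N+1)\tau}$. Let $s\notin\mathcal E_1\cup\mathcal E_2\cup\mathcal E_3$, and let $f$ be Lipschitz of mean zero.

If $\rho_k^{-1/8}\le|\alpha|\le\alpha_0$, then Lemmas~\ref{lem:noisy} and~\ref{lem:veech} give
\[
M_\alpha(T_k/2)\le C\rho_k^{-c}\|f\|_{\Lip},
\]
where $c>0$ depends only on $\Mk$.

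Suppose now that $|\alpha|<\rho_k^{-1/8}$. By \eqref{eq:visits}, every sufficiently long interval $[0,N']$ contains at least $N'/(2L)$ visits. The second part of Lemma~\ref{lem:veech} therefore gives $M_0(\ell)\le C\ell^{-c}\|f\|_{\Lip}$ for all large $\ell$. Cut an orbit segment into pieces of duration between $\rho_k^{1/16}$ and $2\rho_k^{1/16}$. On each piece, $e^{-2\pi i\alpha t}$ is constant up to $O(\rho_k^{-1/16})$. Thus
\[
M_\alpha(T_k/2)\le M_0(\rho_k^{1/16})+C\rho_k^{-1/16}\|f\|_{\Lip}\le C\rho_k^{-c'}\|f\|_{\Lip},
\]
where $c'>0$ depends only on $\Mk$.

Decreasing the exponent absorbs the constant $C$ for large $k$. Passing to unit speed, we obtain \eqref{eq:main} with an exponent that depends only on $\Mk$. The induction on $\dim\Mk$ described at the start of this section completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spec} and Theorem~\ref{th:gap}]
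By the spectral theorem, the square of the $L^2$ norm in $x$ of the average in \eqref{eq:main} equals
\[
\int_\R\Bigl(\frac{\sin\pi T(\beta-\alpha)}{\pi T(\beta-\alpha)}\Bigr)^2d\sigma_f^\theta(\beta)\ \ge\ \frac4{\pi^2}\,\sigma^\theta_f\Bigl(\Bigl[\alpha-\frac1{2T},\alpha+\frac1{2T}\Bigr]\Bigr).
\]
Taking $T=T_k$ gives the first claim of the corollary.

A set of packing dimension less than $2\vartheta_g$ is covered by countably many compact sets of upper box dimension less than $2\vartheta_g$. Each of these is covered by $o(r_k^{-2\vartheta_g})$ intervals of length $2r_k$, so it is $\sigma_f^\theta$-null when $f$ is Lipschitz of mean zero. The functions whose spectral measure vanishes on a given Borel set form a closed subspace of $L^2$. The conclusion therefore extends to all $f\in L^2$ of mean zero.

In particular these spectral measures have no atoms. So every $\theta\notin\mathcal E$ is weakly mixing, and Theorem~\ref{th:gap} follows.
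\end{proof}

\end{document}
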